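# On $p$-adic $L$-functions in families and their Euler systems of rank $r$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perrin-Riou conjectured that a motive has a $p$-adic $L$-function and, separately, that this function comes from an Euler system of rank $r$. We prove that the second assertion follows from the first when the first is assumed in families. Consider any rule which attaches $p$-adic $L$-functions to families of Galois representations, has their expected formal properties, and has a pole at the trivial representation. We show that it is the localization of Euler systems of rank $r$ and satisfies one divisibility in Kato's equivariant main conjecture. We assume no large image, ordinarity, automorphy or weak Leopoldt conjecture. As an application, the upper bound in the Bloch–Kato conjecture in analytic rank zero is reduced to the existence of $p$-adic $L$-functions in families.

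## 1. Introduction

Let $p$ be an odd prime, and let $\mathcal O$ be the ring of integers of a finite extension $\Phi$ of $\mathbb Q_p$, with maximal ideal $\mathfrak m$. Let $T$ be a free $\mathcal O$-module of finite rank with a continuous action of $G=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, unramified at almost all primes. Put
$$V=T\otimes\Phi,\qquad T^D=\mathrm{Hom}(T,\mathcal O(1)),\qquad T^*=T^D\otimes\Phi/\mathcal O,\qquad r=\dim V^-,$$
where $V^-$ is the $(-1)$-eigenspace of complex conjugation. Suppose that $V^D$ is the realization of a critical motive $\mathcal M$ with $L(\mathcal M,0)\ne0$. Bloch and Kato [BK] predict that $H^1_f(\mathbb Q,T^*)$ is finite, with order determined by this $L$-value. Perrin-Riou's approach [PR1, PR2] to this prediction has three steps:

- (i) Construct a $p$-adic $L$-function. This is a *local* object, which we view as an alternating $r$-form on the Iwasawa cohomology of $T^D$ at $p$.
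- (ii) Construct an Euler system of rank $r$, a *global* object, whose localization is this function.
- (iii) Use the Euler system to bound the Selmer group.

Büyükboduk [Bü] carries out (iii) for arbitrary $r$ under large image hypotheses, and takes (i) and (ii) as his Conjectures 1 and 2. Step (iii) has since been developed much further. Burns, Sakamoto and Sano [BS, BSS] constructed higher rank Kolyvagin derivatives. Sakamoto and Kurihara [SK] show, under suitable hypotheses, that the Euler systems of rank $r$ form a free module of rank one. Xu [Xu] removes the large image hypothesis from the bound on $\mu$-invariants.

To reach $L$-values, all these results need (ii) as an input. That step is known only for special representations, typically through explicit geometric constructions.

In this article we prove that (ii) and (iii) are consequences of (i), provided that (i) holds for all families of Galois representations. The argument has two parts.

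1. A Selmer class defines an extension of the trivial representation by $V$. After allowing ramification at two auxiliary primes, we deform this extension to first order so that its trivial quotient disappears. Unless the $L$-function of $V$ vanishes, the $L$-function of $V\oplus\mathbf 1$ inherits the pole of the zeta function. We show that this pole cannot extend to the deformation (§3.1). Thus Selmer classes force zeros.
2. We twist by tamely ramified characters until the Selmer complex is given by a generic matrix (§3.2). Its determinant is then reduced, and vanishing becomes divisibility (§§3.3–3.4).

The first part is the new ingredient. It runs in the opposite direction to Ribet's method [Ri], which produces a Selmer class from a zero. Its abelian prototype is Serre's observation [Se1] that a pseudo-measure on $\mathbb Z_p^2$ has no pole. The use of auxiliary primes in pairs is familiar from [KLR].

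The second part uses known techniques. We patch with an ultrafilter as in [Sw]. The computation of tame Bockstein maps by commutators appears in [Xu, §4], where it is attributed to [OAI] and to work of Fan and Wan. We prove the version that we need.

### 1.1. Notation and Hypotheses

We write $\kappa$ for the cyclotomic character, $G_\ell\supset I_\ell$ for decomposition and inertia groups, and $\mathrm{Fr}_\ell$ for arithmetic Frobenius. For a finite set $S\ni p$ of primes, $G_S$ is the Galois group of the maximal extension unramified outside $S\cup\{\infty\}$.

A *coefficient ring* is a complete noetherian local $\mathbb Z_p$-algebra $R$ with finite residue field. A *family* over $R$ is a free $R$-module $T$ of finite rank with a continuous action of $G$, unramified at almost all primes. We define $T^D$ and $r=r(T)$ as above, and put
$$d_T(\sigma)=\det(1-\sigma\mid T)\qquad(\sigma\in G).$$

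A *level structure* on $T$ consists of an unramified $R$-free $G_\ell$-quotient $T\to U_\ell$ for each $\ell\neq p$, with $U_\ell=T$ for almost all $\ell$. It records the Euler factors
$$P_\ell(U_\ell)=\det(1-\ell^{-1}\mathrm{Fr}_\ell\mid U_\ell)$$
that are kept in the $L$-function of $T^D$. *Level $S$* means that $U_\ell=0$ for $\ell\in S$ and $U_\ell=T$ otherwise. Families will always carry a level structure.

**Definition 1.1.** A *system of $p$-adic $L$-functions* assigns to each family $T$ and each $\sigma\in G$ an alternating $R$-multilinear form
$$L_\sigma(T):H^1(\mathbb Q_p,T^D)^{r}\longrightarrow R.$$
For $r=0$ this is an element of $R$. The form depends linearly on a basis of $\det T^-$, which we suppress, and is invariant under isomorphisms. We require the following.

- **(L.1)** *(Congruences)* The forms commute with base change along local homomorphisms of coefficient rings.
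- **(L.2)** *(Euler factors)* Replacing $U_\ell$ by $0$ multiplies $L_\sigma(T)$ by $P_\ell(U_\ell)$.
- **(L.3)** *(Direct sums)* $L_\sigma(T\oplus T')=\pm L_\sigma(T)\wedge L_\sigma(T')$, with a sign independent of $\sigma$.
- **(L.4)** *(Denominators)* $d_T(\sigma')L_\sigma(T)=d_T(\sigma)L_{\sigma'}(T)$ for all $\sigma,\sigma'$.
- **(L.5)** *(Pole)* For the trivial representation with all $U_\ell=\mathbb Z_p$, we have $L_\sigma(\mathbb Z_p)=a_0\log_p\kappa(\sigma)$ with $a_0\ne0$.

**Remark 1.2.** The $p$-adic $L$-function itself is $L(T)=L_\sigma(T)/d_T(\sigma)$, whenever $d_T(\sigma)$ is a non-zero-divisor. Thus (L.4) extends Serre's notion of a pseudo-measure. Hypothesis (L.5) is the pole of the Kubota–Leopoldt zeta function, for which $a_0=\pm(1-1/p)$. None of the hypotheses mentions global cohomology.

**Remark 1.3.** Such a system is predicted by the conjectures of Kato and Fukaya–Kato [Ka, FK]: one normalizes the determinants $B_\sigma$ of §2.1 by the conjectural zeta elements. See [Lo] for a discussion of $p$-adic $L$-functions over deformation rings.

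### 1.2. Statements of the Main Results

Let $T$ be defined over $\mathcal O$ and unramified outside $S$. Let $\mathbb Q_\infty$ be the cyclotomic $\mathbb Z_p$-extension. Fix $\gamma\in I_p$ generating its Galois group, and write $\Lambda=\mathcal O[[X]]$ for the Iwasawa algebra, with $\gamma\mapsto1+X$.

Let $K$ run through the finite abelian $p$-extensions of $\mathbb Q$ unramified at $S$. Let $S_K$ be the union of $S$ and the primes ramified in $K$. Put
$$\Delta_K=\mathrm{Gal}(K/\mathbb Q),\qquad \Lambda_K=\Lambda[\Delta_K],\qquad T_K=T\otimes\Lambda_K,$$
with the tautological action on $\Lambda_K$ and with level $S_K$. The element $d(\gamma)=d_{T_K}(\gamma)$ lies in $\Lambda$ and is non-zero modulo $\mathfrak m$, so $L(T_K)$ is defined. Let $z=(z_K)$ be the basic system, which comes from a basis of the determinant of global cohomology (§2.2).

**Theorem A** (Theorem 3.6, Corollary 4.1). *Let $L$ be any system of $p$-adic $L$-functions, and suppose that $V$ is absolutely irreducible. There is $\lambda\in\varprojlim_K\Lambda_K$ such that*
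$$L(T_K)=\lambda_K\cdot\mathrm{loc}_p(z_K)\qquad\text{for all }K.$$
*If $\dim V\ge2$, then $c=\lambda z$ is an Euler system of rank $r$ whose localization is $L$. If moreover $L(T_{\mathbb Q})\ne0$, then $H^2(G_S,T_{\mathbb Q})$ is $\Lambda$-torsion and*
$$\mathrm{char}\,H^2(G_S,T_{\mathbb Q})\ \Big|\ \mathrm{char}\big(\wedge^r_0H^1(G_S,T_{\mathbb Q})/\Lambda c_{\mathbb Q}\big).$$

Kato's main conjecture asserts that $\lambda$ is a unit. Theorem 4.2 reduces this remaining assertion to the Artin representations of a single number field.

Conjecture 4.4 below states that some system interpolates the complex $L$-values of motives.

**Theorem B** (Theorem 4.5, Corollary 4.6). *Assume Conjecture 4.4. Let $\mathcal M$ be a critical motive with semisimple realization $V^D$, and suppose that $H^0(\mathbb Q_p,V)=H^0(\mathbb Q_p,V^D)=0$. If $L_S(\mathcal M,0)\neq0$, then $H^1_f(\mathbb Q,T^*)$ is finite. In particular, for any abelian variety $A$ over any number field $k$, if $L(A,1)\ne0$ then $A(k)$ and the $p$-part of the Tate–Shafarevich group are finite.*

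The proof also gives the expected upper bound for the order of the Selmer group (Theorem 4.3).

Theorem A is an unconditional statement about systems, while Theorem B is conditional. Compared with [Bü, Theorem B], it dispenses with the Euler system conjecture, the weak Leopoldt conjecture, large image, self-duality and crystallinity. In exchange, it assumes $p$-adic $L$-functions for all families, including those over finite rings, rather than for one motive. We claim no new unconditional case of the Bloch–Kato conjecture.

## 2. Preliminaries: Local conditions and Selmer complexes

We use freely the perfectness, base change and duality theorems for Galois cohomology, for which see [Ne].

### 2.1. Selmer complexes and their determinants

Let $T$ be a family over $R$, and let $S$ contain $p$ and all $\ell$ with $U_\ell\ne T$. Let $R\Gamma_s(\mathbb Q_\ell,U_\ell)$ be the cone of inflation from $G_\ell/I_\ell$ to $G_\ell$. It is represented by the endomorphism $1-\ell^{-1}\mathrm{Fr}_\ell$ of $U_\ell$, placed in degrees $1,2$. Writing $\mathrm{fib}$ for the cone shifted by $-1$, put
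$$C(T)=\mathrm{fib}\Big(R\Gamma(G_S,T)\to\bigoplus_{\ell\in S,\ \ell\ne p}R\Gamma_s(\mathbb Q_\ell,U_\ell)\Big).$$
This perfect complex is independent of $S$, commutes with base change, and has Euler characteristic $-r$. It has amplitude $[0,2]$, because global $H^2$ surjects onto the sum of the local $H^2$ once $p$ is omitted.

An $r$-tuple $y=(y_i)$ in $H^1(\mathbb Q_p,T^D)$ defines, by local duality,
$$D(T,y)=\mathrm{fib}\big(C(T)\to R^r[-1]\big).$$
The elements of $H^1(D(T,y))$ will be called *Selmer classes*. They are the $c\in H^1(G_S,T)$ whose image in each $U_\ell$ is unramified and which satisfy $y_i\cup c=0$ for all $i$.

For $\sigma\in G$, evaluation of cochains at $\sigma$ maps $C(T)$ to $[T\xrightarrow{\sigma-1}T]$. The fibre of this map has no $H^0$ over the residue field. It is therefore represented by a matrix
$$\partial:R^{m+r}\to R^m$$
in degrees $1,2$. Each $y_i$ gives a linear form on $R^{m+r}$, well defined modulo the rows of $\partial$. Define
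$$B_\sigma(T)(y)=\det(\partial,y_1,\dots,y_r).$$
This alternating form is well defined up to a unit independent of $y$.

**Lemma 2.1.**
1. *Up to units, $B_\sigma$ satisfies* (L.1), (L.2) *and* (L.3).
2. *Let $R\to\mathcal A$ be a homomorphism to a local ring over which $D(T,y)$ is represented by a square matrix $M$ in degrees $1,2$. Then $B_\sigma(T)(y)=d_T(\sigma)\det M$ up to a unit of $\mathcal A$.*

*Proof.* Base change and direct sums are clear. For the other two assertions, the exact triangle relating the complexes gives a block triangular matrix. Its additional diagonal block is $1-\ell^{-1}\mathrm{Fr}_\ell$ in the first case and $\sigma-1$ in the second. ∎

### 2.2. The basic Euler system

For a finitely generated $\Lambda_K$-module $Y$, let $\wedge_0^rY$ consist of the elements of $\mathrm{Frac}(\Lambda_K)\otimes\wedge^rY$ on which every exterior product of $r$ linear forms $Y\to\Lambda_K$ takes a value in $\Lambda_K$.

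**Definition 2.2.** An *Euler system of rank $r$* is a collection $c_K\in\wedge_0^rH^1(G_{S_K},T_K)$ such that, for $K\subset K'$, the element $c_{K'}$ projects to
$$\prod_{q\in S_{K'}\setminus S_K}P_q(T_K)\cdot c_K .$$

This is the $\Lambda$-adic form of the definition in [Bü, §3].

Take the matrix $\partial$ for $T_K$ and $\gamma$. Its maximal minors define an element of $\mathrm{Frac}(\Lambda_K)\otimes\wedge^r\ker\partial$, which is zero on the components where $\partial$ is not surjective. After inverting $d(\gamma)$ we have $\ker\partial=H^1(G_{S_K},T_K)$. Let $z_K$ be this element divided by $d(\gamma)$. Its localization is the form
$$\mathrm{loc}_p(z_K)=B_\gamma(T_K)/d(\gamma).$$
The next lemma is standard; compare [BS] and [SK, Proposition 2.1].

**Lemma 2.3.** *The $z_K$ can be normalized by units to satisfy the relations of Definition 2.2. If $V$ is absolutely irreducible of dimension at least $2$, they form an Euler system. If also $z_{\mathbb Q}\ne0$, then*
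$$\mathrm{char}\big(\wedge_0^rH^1(G_S,T_{\mathbb Q})/\Lambda z_{\mathbb Q}\big)=\mathrm{char}\,H^2(G_S,T_{\mathbb Q}).$$

*Proof.* The relations hold up to units, as in Lemma 2.1. Since $\Lambda_{K'}^\times\to\Lambda_K^\times$ is onto, we can normalize along a cofinal chain of fields and then project to the others.

The remaining assertions can be checked at a height one prime of $\Lambda_K$. The fibre of $T_K$ there has no invariants: above $p$ because $d(\gamma)$ is a unit, and elsewhere by irreducibility. So $C(T_K)$ is locally a two-term complex, and $z_K$ is its vector of maximal minors up to a unit. The local ring is Gorenstein of dimension one, so linear forms on the kernel extend to the free module. This proves integrality. For $K=\mathbb Q$, the last assertion follows from elementary divisors. ∎

### 2.3. Global duality and pairs of primes

Fix a generator of $\mathbb Z_p(1)$. For $q\ne p$, let $\iota_q\in I_q$ map to it under the tame character.

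**Lemma 2.4.** *Let $Z$ be a finite $G_S$-module killed by $p^k$, and put $Z^*=\mathrm{Hom}(Z,\mu_{p^k})$. Let $\sigma\in G$ and $\nu\in Z$ satisfy $\sigma\nu=\kappa(\sigma)\nu$. Let $\omega\in G$ act trivially on $Z$ and $\mu_{p^k}$, and suppose that every cocycle $G_S\to Z^*$ vanishes at $\omega$.*

*Given a finite Galois extension $F/\mathbb Q$, there are distinct primes $q,q'\notin S$ with Frobenius elements $\sigma$ and $\sigma\omega$ on $F(Z,\mu_{p^k})$, and a class $\xi\in H^1(G_{S\cup\{q,q'\}},Z)$ which is trivial at every prime of $S$ and satisfies*
$$\xi(\iota_q)=\nu,\qquad\xi(\iota_{q'})=-\nu.$$

*Proof.* Enlarge $F$ so that the finitely many cocycles $G_S\to Z^*$ factor through it, and choose $q,q'$ by Chebotarev. Then $\nu$ and $-\nu$ define singular local classes at $q$ and $q'$. By Poitou–Tate duality, $\xi$ exists if these classes are orthogonal to every $b\in H^1(G_S,Z^*)$. Up to a unit, the pairing is
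$$\langle\nu,b(\sigma)\rangle-\langle\nu,b(\sigma\omega)\rangle=0.\qquad∎$$

### 2.4. Limits of tame twists

Fix a non-principal ultrafilter on the positive integers $N$. The expressions "most $N$" and "limit" refer to it.

A *direction* is a sequence $\psi$ of characters $\psi_N:G\to\mathbb Z/p^N$, each ramified at no more than two primes. These *auxiliary* primes lie outside $S$ and are congruent to $1$ modulo $p^N$.

Start with a family $T$ of rank $n$ over $R_1$ and with directions $\psi_1,\dots,\psi_m$ having disjoint ramification. Put $R=R_1[[u_1,\dots,u_m]]$ and
$$T_N=(T\otimes R/\mathfrak m_R^N)\otimes\prod_i(1+u_i)^{\psi_{i,N}}.$$
We twist the level structure, and set $U_q=0$ at the auxiliary primes. Let $\Sigma_N$ be the union of $S$ and these primes. The sequence $\mathbf T=(T_N)$, or any base change of it, will be called an *ultra-family*.

The group $\mathcal G=\prod_NG$, which contains $G$ diagonally, acts on $R^n$ by passage to the limit. The restriction to $G_p$ is an ordinary continuous representation, since modulo $\mathfrak m_R^k$ it is the same for most $N$. For $\sigma\in\mathcal G$ and a tuple $y$ in $H^1(\mathbb Q_p,\mathbf T^D)$, we define $\kappa(\sigma)$, $d(\sigma)$, $L_\sigma(\mathbf T)(y)$ and $B_\sigma(\mathbf T)(y)$ as limits. They inherit (L.1)–(L.4) and Lemma 2.1 respectively.

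A *cochain* for $\mathbf T$ is a sequence of cochains of $G_{\Sigma_N}$ with values in $T_N$, modulo sequences tending uniformly to zero. It is determined by its values on $\mathcal G$. The resulting complex is the inverse limit over $k$ of the ultraproducts of the complexes for $T_N/\mathfrak m_R^k$.

The residual representation is fixed and $\#\Sigma_N$ is bounded. Hence, for each $k$, the cohomology groups of $T_N/\mathfrak m_R^k$ have bounded order. As ultraproducts are exact, the complex is represented by the limit of minimal free complexes for the $T_N$. Base change, cup products, local invariants and duality therefore pass to the limit.

We write $H^i(\Sigma,-)$ for this cohomology. We write $v\in\Sigma$ for a prime of $S$ or one of the sequences of auxiliary primes.

## 3. From $p$-adic $L$-functions to Euler systems of rank $r$

Fix a system $L$ of $p$-adic $L$-functions.

### 3.1. The pole and Selmer classes

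In this subsection $T$ is a family over a *finite* coefficient ring $R$, and $c$ is a cocycle representing a Selmer class for $(T,y)$. Let $W=T\oplus R$, with $g$ acting by
$$\begin{pmatrix}g&c(g)\\0&1\end{pmatrix},$$
and let $\mathrm{pr}:W\to R$ be the projection. The adjugate of $1-g$ on $W$ is $w\mapsto \mathrm{pr}(w)\,v_g$, where
$$v_g=\big(\mathrm{adj}(1-g\mid T)\,c(g),\ d_T(g)\big).$$
Consequently $gv_g=v_g$, and $v_{g_1gg_1^{-1}}=g_1v_g$ for all $g_1$. Put $P(\sigma)=\det(1-\kappa(\sigma)^{-1}\sigma\mid W)$.

**Proposition 3.1.** *Let $\sigma\in G$, and let $\varphi:W\to R$ be a linear form with $\varphi\circ\sigma=\kappa(\sigma)^{-1}\varphi$. Then for every $g\in G$,*
$$P(\sigma)^2\cdot L_g(\mathbb Z_p)\cdot d_T(\sigma)\,d_T(g)\cdot\varphi(v_g)\cdot L_g(T)(y)=0 .$$

*Proof.* The endomorphism $\nu:w\mapsto\varphi(w)v_\sigma$ satisfies $\sigma\nu\sigma^{-1}=\kappa(\sigma)\nu$. Apply Lemma 2.4 with $Z=\mathrm{End}(W)$ and $\omega=1$, taking $F$ to contain the splitting field of $W$. We obtain primes $q,q'$ and a cocycle $\xi$ with $\xi(\iota_q)=\nu$, whose class is trivial at $S$. This gives a deformation over $R[\eta]/(\eta^2)$,
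$$g\longmapsto(1+\eta\xi(g))\,g|_W=\begin{pmatrix}g+\eta\alpha(g)&c(g)+\eta c'(g)\\ \eta b(g)&1+\eta\delta(g)\end{pmatrix}.$$
Over $\widetilde R=R[s,\epsilon]/(s^2,\epsilon^2)$, define $\widetilde W$ by
$$g\longmapsto\begin{pmatrix}g+s\epsilon\,\alpha(g)&s\,c(g)\\ \epsilon\, b(g)&1+s\epsilon\,\delta(g)\end{pmatrix}.$$
The passage from the first shape of matrix to the second is a ring homomorphism, so $\widetilde W$ is a representation. It also preserves determinants, under $\eta\mapsto s\epsilon$.

*Local data.* For $\ell\in S$, the cocycle $\xi$ is a coboundary on $G_\ell$. So $\widetilde W|_{G_\ell}$ is isomorphic to the extension defined by $sc$, through an isomorphism that is the identity modulo $(s,\epsilon)$.

For $\ell\neq p$ in $S$, the quotient of this extension by $\ker(T\to U_\ell)\otimes\widetilde R$ is unramified, because $c$ is a Selmer class. We take it as the level structure at $\ell$. At $q$ and $q'$ we take $0$, and at all other primes we take $\widetilde W$.

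At $p$, the obstruction to lifting $y_i$ to $H^1(\mathbb Q_p,\widetilde W^D)$ is $\pm s\,(y_i\cup c)=0$. Choose lifts $\tilde y$.

*The $L$-function.* Modulo $(s,\epsilon)$, the family $\widetilde W$ is $T\oplus R$ with the Euler factors at $q,q'$ removed. By (L.1)–(L.3),
$$L_g(\widetilde W)(\tilde y)\equiv\pm P(\sigma)^2\,L_g(\mathbb Z_p)\,L_g(T)(y)\pmod{(s,\epsilon)}.\tag{3.1}$$

*The denominators.* Since $\det(1-g\mid W)=0$, the formula for the derivative of a determinant gives
$$d_{\widetilde W}(g)=-s\epsilon\,\beta(g),\qquad\beta(g)=\mathrm{pr}\big(\xi(g)v_g\big).$$
Put $g'=\iota_qg$. It acts on $W$ as $g$ does, and $\xi(g')=\nu+\xi(g)$. Hence
$$\beta(g')-\beta(g)=\mathrm{pr}(\nu v_g)=d_T(\sigma)\varphi(v_g).\tag{3.2}$$

We have $L_{g'}(\mathbb Z_p)=L_g(\mathbb Z_p)$ by (L.5). Thus (L.4) for $\widetilde W$, together with (3.1), gives
$$P(\sigma)^2L_g(\mathbb Z_p)\big(\beta(g')L_g(T)(y)-\beta(g)L_{g'}(T)(y)\big)=0.$$
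Finally, (L.4) for $T$ gives $d_T(g)L_{g'}(T)=d_T(g)L_g(T)$. Multiply the last display by $d_T(g)$ and use (3.2). ∎

### 3.2. Choosing the correct twists

Let $\mathbf T$ be an ultra-family of rank $n$ over $R$, and let $y$ be an $r$-tuple of local classes. Let $x:R\to\mathcal O_E$ be a local homomorphism to the ring of integers of a local field $E$, of characteristic $0$ or $p$. Write $V_x$ for the fibre of $\mathbf T$ over $E$, and put $D_x=D(\mathbf T,y)\otimes^{\mathbf L}E$. Consider the following conditions.

- **(a)** $V_x$ is absolutely irreducible under $\mathcal G$.
- **(b)** There is $\tau\in\mathcal G$ with $\kappa(\tau_N)=1$, such that $\tau_N$ acts on $T_N$ by a scalar. Its scalar $t$ on $V_x$ satisfies $t^2\ne1$.
- **(c)** $H^2(\mathbb Q_p,V_x)=0$, and $y$ maps $H^1(\mathbb Q_p,V_x)$ onto $E^r$. For every other $v\in\Sigma$, either $U_v\otimes E=(V_x)_{I_v}$, or $U_v=0$ and $H^2(\mathbb Q_v,V_x)=0$.

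Call a new direction $\psi$ *adapted to $\tau$* if:

- $\psi_N$ vanishes on the decomposition groups at $\Sigma_N$;
- it is ramified at two new primes, and is surjective on their inertia groups;
- their Frobenius elements act on $T_N$ as $\tau_N$ does.

Such directions exist by Lemma 2.4. When we adjoin one, we extend $x$ by sending the new variable to $0$. The new Euler factors at $x$ equal $(1-t)^n\neq0$, so $D_x$ does not change.

**Proposition 3.2.** *Assume* (a)–(c). *Then $D_x$ has cohomology only in degrees $1$ and $2$, of a common dimension $e$. One can adjoin $e^2$ adapted directions so that, near $x$, the complex $D$ is represented by an $e\times e$ matrix $M$ with $M(x)=0$, whose derivatives at $x$ in the new variables form a basis of $M_e(E)$.*

*The directions can be chosen adapted simultaneously for a second ultra-family with the same sets $\Sigma_N$, on which $\tau$ acts by scalars.*

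*Proof.* For $v\in\Sigma$, let $D_v$ be the fibre of the map from $R\Gamma(\mathbb Q_v,V_x)$ to $R\Gamma_s(\mathbb Q_v,U_v\otimes E)$, or to $E^r[-1]$ if $v=p$. By (c), $H^i(D_v)=0$ for $i\ge2$. There is a triangle
$$R\Gamma_c(\Sigma,V_x)\to D_x\to\bigoplus_vD_v .$$
By (b), neither $V_x$ nor $V_x^D$ has invariants. The first assertion follows, since $D_x$ has Euler characteristic zero. Duality identifies $H^2(D_x)^\vee$ with the space of $b\in H^1(\Sigma,V_x^D)$ orthogonal to every $H^1(D_v)$.

The derivative of $M$ along a direction $\psi$ is the Bockstein map $\beta_\psi:H^1(D_x)\to H^2(D_x)$. We must show that these maps span all linear maps.

Let $a$ and $b$ run through bases of $H^1(D_x)$ and $H^2(D_x)^\vee$. Since $t\ne1$, we may represent them by cocycles vanishing at $\tau$. The class $a\cup b\in H^2(\Sigma,E(1))$ is locally trivial. It is therefore zero, because $\mathbb Q$ has class number one. Choose cochains $\vartheta$ with $d\vartheta=a\cup b$.

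For $g_1,g_2\in\mathcal G$ put
$$\omega=\big[[\tau,g_1],[\tau,g_2]\big].$$
This is a commutator of elements acting trivially on the ultra-families and on $\mu_{p^\infty}$. So it is killed by $a$, by $b$, and by all Kummer cocycles.

Apply Lemma 2.4 to $Z=\mathbb Z/p^N$, $\nu=1$, $\tau_N$ and $\omega_N$. Take $F$ so large that the representations and our chosen cochains at index $N$ factor through it. We obtain an adapted direction $\psi$ with Frobenius elements $\tau$ and $\tau\omega$. Both $a$ and $b$ vanish on the two new decomposition groups.

The twist by $\psi$ is trivial at the old primes. Hence $\beta_\psi(a)$ is the image of the compactly supported class $\psi\cup a$, with all local components zero. As $\psi\cup a\cup b=-d(\psi\cup\vartheta)$, we get
$$\langle\beta_\psi(a),b\rangle=\pm\sum_v\mathrm{inv}_v(\psi\cup\vartheta)=\pm\big(\vartheta(\tau\omega)-\vartheta(\tau)\big)=\pm\vartheta(\omega).$$
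Here only the two new primes contribute, and $\vartheta$ is an unramified cocycle at each of them.

For $g,g'$ acting trivially on $V_x$ and $\mu_{p^\infty}$, we have
$$\vartheta(gg')=\vartheta(g)+\vartheta(g')-\langle a(g),b(g')\rangle.$$
Also $a([\tau,g])=(t-1)a(g)$ and $b([\tau,g])=(t^{-1}-1)b(g)$ for all $g$. Therefore
$$\vartheta(\omega)=\pm(t-1)(t^{-1}-1)\big(\langle a(g_1),b(g_2)\rangle-\langle a(g_2),b(g_1)\rangle\big).$$
Replacing $g_1$ by $\tau g_1\tau^{-1}$ multiplies the two terms by $t$ and $t^{-1}$ respectively. Since $t^2\ne1$, the span of the Bockstein forms contains every form $(a,b)\mapsto\langle a(g_1),b(g_2)\rangle$.

Let $a_1,\dots,a_e$ be our basis. The vectors $(a_i(g))_i$ span a $\mathcal G$-submodule of $V_x^e$. If it were proper, (a) would give a linear relation among the $a_i$. So it is all of $V_x^e$, and the same holds for the $b$'s. The forms above therefore span all bilinear forms.

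Choose $e^2$ elements $\omega$ giving a basis, and adjoin the corresponding directions one after another. ∎

### 3.3. Divisibility in characteristic zero

**Proposition 3.3.** *Let $V$ be absolutely irreducible. Let $\mathbf T$ be an ultra-family over $R=\mathcal O[[X,u_1,\dots,u_m]]$ obtained from $T\otimes\Lambda$, with any level structure. Let $x$ be a point of characteristic zero satisfying* (b) *and* (c). *Then $B_\gamma(\mathbf T)(y)$ divides $L_\gamma(\mathbf T)(y)$ in the local ring $R_x$.*

*Proof.* Every fibre is a twist of $V$, so (a) holds. Enlarge $E$ to contain the eigenvalues of $\gamma$ on $V$. Adjoin the directions of Proposition 3.2. Then adjoin $[E:\mathbb Q_p]$ further adapted directions, with variables $w_j$. We keep the name $\mathbf T$.

Let $\mathcal A$ be the ring of germs of $E$-analytic functions at $x$. Over $\mathcal A$, the complex $D$ is represented by the matrix $M$. By the inverse function theorem, the old variables, the entries of $M$ and the $w_j$ form a system of local coordinates.

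**Claim.** *Let $x'$ be an $E$-point near $x$ with $\det M(x')=0$. Suppose that the $\log(1+w_j(x'))$ form a $\mathbb Q_p$-basis of $E$. Then $L_\tau(\mathbf T)(y)$ vanishes at $x'$.*

*Proof of the Claim.* There is a non-zero Selmer class $c$ for $V_{x'}$, which we scale to be integral. It defines a non-split extension $W$ of $\mathcal G$-modules over $E$.

We first construct a suitable $\sigma$. As $\kappa(\gamma)$ has infinite order, there is an eigenvalue $\alpha$ of $\gamma$ on $V_{x'}$ such that no eigenvalue equals $\alpha\kappa(\gamma)$ or $\alpha\kappa(\gamma)^2$ times a root of unity.

The inertia groups of the last directions lie in $\ker\kappa$. By the assumption on the $w_j$, they act on $V_{x'}$ through an open subgroup of the scalars $\mathcal O_E^\times$. For some $i\geq1$, an element $\iota$ of the group they generate therefore acts by $(\alpha\kappa(\gamma))^{-i}$.

Put $\sigma=\gamma^i\iota$. On $V_{x'}$ it has the eigenvalue $\kappa(\sigma)^{-1}$, and neither $1$ nor $\kappa(\sigma)$ is an eigenvalue. Hence $P(\sigma)$, $d(\sigma)$ and $L_\sigma(\mathbb Z_p)$ are all non-zero.

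Choose a non-zero integral linear form $\varphi$ on $W$ with $\varphi\circ\sigma=\kappa(\sigma)^{-1}\varphi$. We have $\mathrm{pr}(v_\sigma)\ne0$, the module $V_{x'}$ is irreducible, and $W$ is non-split. So $v_\sigma$ generates $W$, and $\varphi(g_1v_\sigma)\neq0$ for some $g_1\in\mathcal G$. Put $g=g_1\sigma g_1^{-1}$, so that $\varphi(v_g)\ne0$.

For each $k$ and most $N$, Proposition 3.1 applies modulo $p^k$ to $c_N$, $\sigma_N$, $\varphi$ and $g_N$. In the limit, its identity holds in $\mathcal O_E$. Every factor but the last is non-zero, so $L_g(\mathbf T)(y)$ vanishes at $x'$. Since $d(g)\ne0$, the Claim follows from (L.4). ∎

The condition on the $w_j$ is dense. By continuity, $L_\tau(\mathbf T)(y)$ vanishes at all $E$-points near $x$ where $\det M=0$. Expand it in the local coordinates, and separate the parts homogeneous in the entries of $M$. Each coefficient is a polynomial in $M$ vanishing on all singular matrices, so it is divisible by $\det M$. Thus
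$$L_\tau(\mathbf T)(y)\in\det M\cdot\mathcal A.$$

Now $d(\tau)$ is a unit in $\mathcal A$, and $L_\gamma=d(\gamma)d(\tau)^{-1}L_\tau$. Lemma 2.1(2) shows that $B_\gamma(\mathbf T)(y)$ divides $L_\gamma(\mathbf T)(y)$ in $\mathcal A$. Set the new variables to zero and cancel the new Euler factors, which are units at $x$. The proposition follows, because the analytic local ring is faithfully flat over $R_x$. ∎

### 3.4. Integrality and descent

Fix $K$ and an integer $h\ge1$. Choose a prime $\ell_0\notin S_K$ that splits completely in $\mathbb Q(\mu_{p^h},p^{1/p^h})$. Let $H$ be the quotient of $\mathrm{Gal}(\mathbb Q(\mu_{\ell_0})/\mathbb Q)$ of order $p^h$. Then $G_p$ maps trivially to $H$. Put
$$R_0=\mathcal O[\Delta_K\times H]\Big/\Big(\sum_{g\in H}g\Big).$$
This local ring is reduced and finite free over $\mathcal O$, and it maps onto $\mathcal O[\Delta_K]/p^h$. Write $\mathfrak m_0$ for its maximal ideal.

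Let $\tau\in I_{\ell_0}$ generate $H$, and let $t_0$ be its image in $R_0$. Every character of $R_0$ sends $t_0$ to a non-trivial root of unity of odd order. In particular, $1-t_0$ is a non-zero-divisor. We start from the family $T\otimes R_0[[X]]$ of level $S'=S_K\cup\{\ell_0\}$.

**Proposition 3.4.** *Suppose that $V$ is semisimple of dimension $n$. There are directions such that the resulting ultra-family $\mathbf T$ over $R=R_0[[X,u_1,\dots,u_m]]$ has the following properties.*
1. *$B_\gamma(\mathbf T)(y_0)\not\equiv0\pmod{\mathfrak m_0}$ for some $y_0$.*
2. *Outside a closed subset of codimension at least $2$ in $\mathrm{Spec}\,R[1/p]$, the groups $H^0(\mathbb Q_p,V_x)$ and $H^2(\mathbb Q_p,V_x)$ vanish, and so does $H^2(\mathbb Q_v,V_x)$ for every auxiliary $v$.*
3. *At $u=0$, each auxiliary Euler factor equals $(1-t_0)^n$.*

*Proof.* *The first direction.* Let $F$ be the field cut out by $T$, $R_0$ and $\mu_{p^\infty}$. The Lie algebra of its Galois group is reductive, so it has no non-abelian solvable quotient. Hence $F$ does not contain all $p$-power roots of $p$. Choose $g\in G_F$ that moves one of them.

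Let $q_N$ have Frobenius $\tau g$ on the field cut out by our family modulo the $N$th power of the maximal ideal, by $\mu_{p^N}$ and by $p^{1/p^N}$. Let $\psi_{1,N}$ be the character of conductor $q_N$ with $\psi_{1,N}(\iota_{q_N})=1$. By Kummer theory, $\psi_{1,N}(\mathrm{Fr}_p)$ has the same valuation as the Kummer cocycle of $p$ at $g$, for $N$ large. So $\psi_1(\mathrm{Fr}_p)\ne0$.

The element $\tau'=(\tau\iota_{q_N})_N$ acts by the scalar $t_0(1+u_1)$. All further directions will be adapted to $\tau'$.

*The other directions.* Extend the residue field to a finite field $\mathbb F$ over which the constituents $J$ of $T/\mathfrak mT$ are absolutely irreducible. Each $J$ gives an ultra-family $\mathbf J$ over $\mathbb F[[X,u]]$. Consider its point over $\mathbb F((X))$ defined by
$$1+u_1=(1+X)^j,\qquad u_i=0\quad(i>1).$$
Choose the integer $j\neq0$ so that the twisting character has infinite order on $G_\ell$ for every $\ell\in S'$. This excludes finitely many $j$.

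At this point, local $H^0$ and $H^2$ vanish at every $v\in\Sigma$. For auxiliary $v$, this is because inertia or Frobenius acts by $(1+X)^j$. In particular, $H^1(\mathbb Q_p,\mathbf J^D)$ spans the local $H^1$ of the dual fibre. We can thus choose $y_J$ so that (a)–(c) hold for $\tau'$.

Apply Proposition 3.2, with directions that are also adapted for $\mathbf T$. The leading term of $\det M$ is the determinant of a generic matrix, so $B_\gamma(\mathbf J)(y_J)\ne0$. Do this for each $J$ in turn. Later directions preserve the non-vanishing, since their Euler factors are non-zero.

Over $\mathbb K=\mathrm{Frac}\,\mathbb F[[X,u]]$, each $C(\mathbf J)$ now has $H^2=0$, and its $H^1$ injects into the local $H^1$ at $p$. Both properties pass to extensions, because local $H^0$ vanishes. They therefore hold for $\mathbf T\otimes\mathbb K$, whose global $H^1$ has dimension $r$.

The module $H^1(\mathbb Q_p,\mathbf T^D)$ spans the dual of the local $H^1$ over $\mathbb K$. So some $y_0$ makes $D(\mathbf T,y_0)\otimes\mathbb K$ acyclic. This proves (1).

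For (2), the conditions at $p$ fail for only finitely many twisting characters of $G_p$. Since $\psi_1(\mathrm{Fr}_p)\ne0$, these correspond to finitely many values of $(X,u_1)$. At the prime of $\psi_1$, the local $H^2$ always vanishes, since $t_0(x)\ne1$. At the primes of $\psi_i$ with $i>1$, it vanishes unless $u_i=0$ and $t_0(1+u_1)=1$. Assertion (3) holds by construction. ∎

**Proposition 3.5.** *Suppose that $V$ is absolutely irreducible, and let $\mathbf T$ be as in Proposition 3.4. Then $L_\gamma(\mathbf T)=\boldsymbol\lambda\, B_\gamma(\mathbf T)$ for some $\boldsymbol\lambda\in R$.*

*Proof.* Fix a character $\chi:R_0\to\mathcal O_\chi$, and work over $R_\chi=\mathcal O_\chi[[X,u]]$. At each $\ell\in S'\setminus\{p\}$, replace $U_\ell=0$ by the twist of the maximal torsion-free unramified quotient of $T\otimes\chi$. This divides $L_\gamma$ and $B_\gamma$ by the same non-zero element, up to a unit.

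Call a closed point of $\mathrm{Spec}\,R_\chi[1/p]$ *good* if it avoids the exceptional set in Proposition 3.4(2). At a good point $x$, the localization of $H^1(\mathbb Q_p,\mathbf T^D)$ is free of rank $n$, with fibre $H^1(\mathbb Q_p,V_x^D)$. Condition (b) holds for $\tau$. So Proposition 3.3 applies to every $y$ that is linearly independent at $x$.

We first compare the two forms over $\mathrm{Frac}\,R_\chi$. There $B_\gamma(y)$ is a non-zero constant times $\det(y_i\cup c_j)$, where $c_1,\dots,c_r$ is a basis of the global $H^1$. The annihilator $Y_0$ of the $c_j$ has codimension $r$.

Suppose that $y$ is linearly independent and that $y_1\in Y_0$. Then $B_\gamma(y)=0$. Proposition 3.3, applied at a good point where $y$ stays independent, gives $L_\gamma(y)=0$. So both forms factor through the $r$-dimensional quotient by $Y_0$, and $L_\gamma=\lambda_\chi B_\gamma$ for some $\lambda_\chi\in\mathrm{Frac}\,R_\chi$.

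At a good point $x$, some $r$ elements of a local basis have $B_\gamma(y)\ne0$ in $R_\chi$. Proposition 3.3 shows that $\lambda_\chi$ is regular at $x$. The ring $R_\chi[1/p]$ is normal and Jacobson, and the exceptional set has codimension at least $2$. Hence $\lambda_\chi\in R_\chi[1/p]$.

Letting $\chi$ vary, we obtain $\boldsymbol\lambda\in R[1/p]$ with $\boldsymbol\lambda B_\gamma(y_0)=L_\gamma(y_0)\in R$. The power series $B_\gamma(y_0)$ has a unit coefficient, so it is a non-zero-divisor modulo $p$. Therefore $\boldsymbol\lambda\in R$. ∎

**Theorem 3.6.** *If $V$ is absolutely irreducible, there is $\lambda\in\varprojlim\Lambda_K$ with $L(T_K)=\lambda_K\,\mathrm{loc}_p(z_K)$ for every $K$.*

*Proof.* Set $u=0$ in Proposition 3.5. Locally at $p$, only the variable $u_1$ enters the twist. The obstruction to lifting a local class from $u=0$ lies in a local $H^2$, which is killed by $\det(1-\gamma\mid\mathbf T^D(-1))$. This is a non-zero element of $\Lambda$, hence a non-zero-divisor in $R_0[[X]]$. So are the auxiliary Euler factors. Cancelling these elements, we find that $L_\gamma$ is an $R_0[[X]]$-multiple of $B_\gamma$ for the family $T\otimes R_0[[X]]$ of level $S'$.

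Locally at $p$, this family is a base change of $T_K$. We may thus evaluate on classes from $H^1(\mathbb Q_p,T_K^D)$, and then apply $R_0[[X]]\to\Lambda_K/p^h$. The Euler factor $P_{\ell_0}(T_K)$ has a unit coefficient as a power series in $X$, so it can be cancelled modulo $p^h$. We obtain
$$L_\gamma(T_K)\equiv\lambda^{(h)}B_\gamma(T_K)\pmod{p^h},\qquad\lambda^{(h)}\in\Lambda_K.\tag{3.3}$$
Any limit point $\lambda_K$ of the $\lambda^{(h)}$ satisfies the required identity for $K$.

For each $K$, the solutions $\lambda_K$ form a non-empty compact set. By (L.1), (L.2) and Lemma 2.3, both sides of the identity satisfy the same norm relations. So projection carries solutions to solutions, and the inverse limit of these sets is non-empty. ∎

**Remark 3.7.** The pole is indispensable. Fix Frobenius lifts, and define
$$L_\sigma(T)=d_T(\sigma)\prod_{\ell\neq p}\det\big(1-\ell^{-1}\mathrm{Fr}_\ell\mid\ker(T\to U_\ell)\big)$$
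if $r(T)=0$, and $L_\sigma(T)=0$ otherwise. This rule satisfies (L.1)–(L.4). It violates Theorem 3.6 for $p=37$ and $T=\mathbb Z_p(32)$, because $37$ divides the numerator of the Bernoulli number $B_{32}$.

Nor can the hypotheses force $\lambda$ to be a unit. One may multiply a system by $\det(f\mid T)$, for any $f\in\mathbb Z_p[G]$ of non-zero augmentation.

## 4. Applications

### 4.1. Applications over $\mathbb Q_\infty$

**Corollary 4.1.** *Suppose that $V$ is absolutely irreducible and $\dim V\ge2$. Then $c=\lambda z$ is an Euler system of rank $r$ with $\mathrm{loc}_p(c_K)=L(T_K)$. If $L(T_{\mathbb Q})\neq0$, then $H^2(G_S,T_{\mathbb Q})$ is torsion and*
$$\mathrm{char}\big(\wedge^r_0H^1(G_S,T_{\mathbb Q})/\Lambda c_{\mathbb Q}\big)=\lambda_{\mathbb Q}\cdot\mathrm{char}\,H^2(G_S,T_{\mathbb Q}).$$

*Proof.* Combine Theorem 3.6 and Lemma 2.3, noting that $z_{\mathbb Q}\ne0$ only if $H^2$ is torsion. ∎

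We say that *the main conjecture holds for $T$* if $L(T_{\mathbb Q})$ and $\mathrm{loc}_p(z_{\mathbb Q})$ generate the same $\Lambda$-module. This does not depend on $S$ and is insensitive to enlarging $\mathcal O$.

Huber and Kings [HK] proposed to reduce the main conjecture for motives to an equivariant statement for an infinite tower of number fields. In our setting, one number field suffices.

**Theorem 4.2.** *Suppose that $V$ is absolutely irreducible and that $T/\mathfrak mT$ is semisimple, with splitting field $F$. If the main conjecture holds for the lattices in the absolutely irreducible representations of $\mathrm{Gal}(F/\mathbb Q)$, then it holds for $T$.*

*Proof.* After a sufficiently ramified extension of $\mathcal O$, every representation has a lattice with semisimple reduction. The decomposition map of a finite group is surjective [Se2, Theorem 33]. So there are direct sums $P,P'$ of such lattices, in absolutely irreducible representations of $\mathrm{Gal}(F/\mathbb Q)$, with
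$$T\oplus P\cong P'\pmod{\mathfrak m}.$$

Apply Proposition 3.4 to $T\oplus P\oplus P'$, with $K=\mathbb Q$. Its conclusions hold for each summand, so Proposition 3.5 attaches an element $\boldsymbol\lambda\in R$ to each. The ultra-families of $T\oplus P$ and $P'$ are isomorphic modulo $\mathfrak m_0$, and $B_\gamma$ is non-zero there. By (L.1) and (L.3), the products of the $\boldsymbol\lambda$ on the two sides agree modulo $\mathfrak m_0$, up to a unit.

For a summand of $P'$ we have $\mathrm{loc}_p(z_{\mathbb Q})\ne0$. Indeed, Iwasawa's weak Leopoldt theorem for cyclotomic extensions shows that $H^2$ is torsion for this summand and for its dual. The hypothesis and (3.3) then show that its $\boldsymbol\lambda$ is a unit once $h$ is large.

Hence the $\boldsymbol\lambda$ of $T$ is a unit. So are the corresponding $\lambda^{(h)}$ and their limit points. ∎

### 4.2. Applications over $\mathbb Q$

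Let $T$ be a direct sum of lattices in absolutely irreducible representations. By (L.3), Theorem 3.6 holds for $T$. Assume that $V$ is de Rham at $p$, and that
$$H^0(\mathbb Q_p,V)=H^0(\mathbb Q_p,V^D)=0,\qquad\dim H^1_f(\mathbb Q_p,V^D)=r.\tag{4.1}$$

Let $y$ be a basis of $H^1_f(\mathbb Q_p,T^D)$ modulo torsion. By (4.1), it lifts to a tuple $\mathbf y$ in $H^1(\mathbb Q_p,T_{\mathbb Q}^D)[1/p]$. By Theorem 3.6 and Lemma 2.1(2), the function $L(T_{\mathbb Q})(\mathbf y)$ is regular at $X=0$. Let $\mathcal L(T)\in\Phi$ be its value. Normalize the absolute value on $\Phi$ so that $|a|^{-1}=\#\mathcal O/a$ for non-zero $a\in\mathcal O$.

**Theorem 4.3.** *If $\mathcal L(T)\ne0$, then $H^1_f(\mathbb Q,V)=0$, the group $H^1_f(\mathbb Q,T^*)$ is finite, and*
$$\frac{\#H^1_f(\mathbb Q,T^*)\cdot\prod_{\ell\in S}\#H^0(\mathbb Q_\ell,T^*)}{\#H^0(\mathbb Q,T^*)\cdot\#H^0(\mathbb Q,V/T)}\ \le\ |\mathcal L(T)|^{-1}.$$
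*Equality holds if and only if the main conjecture holds for $T$.*

*Proof.* We have $\mathcal L(T)=\lambda_{\mathbb Q}(0)\,\delta$, where $\delta$ is the value at $0$ of $B_\gamma(\mathbf y)/d(\gamma)$. Up to a unit, $\delta$ is the determinant of the complex $D=D(T,y)$. Since $\delta\ne0$, this complex has finite cohomology, and
$$|\delta|^{-1}=\#H^2(D)/\#H^1(D).$$
In particular $H^1_f(\mathbb Q,V)=0$. Also, $H^1(D)$ is the torsion subgroup $H^0(\mathbb Q,V/T)$ of $H^1(G_S,T)$.

By [BK, Proposition 3.8], the tuple $y$ identifies $H^1(\mathbb Q_p,T)/H^1_f(\mathbb Q_p,T)$ with $\mathcal O^r$. Poitou–Tate duality gives an exact sequence
$$0\to \mathrm{Sel}^\vee\to H^2(D)\to\bigoplus_{\ell\in S}H^0(\mathbb Q_\ell,T^*)^\vee\to H^0(\mathbb Q,T^*)^\vee\to0.$$
Here $\mathrm{Sel}\subset H^1(G_S,T^*)$ is defined by the condition $H^1_f$ at $p$ and the zero condition at the other primes of $S$.

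The last term is finite by (4.1), so all terms are finite. It follows that $H^1_f(\mathbb Q_\ell,T^*)=0$ for $\ell\in S\setminus\{p\}$, and thus $\mathrm{Sel}=H^1_f(\mathbb Q,T^*)$. The left side of the asserted inequality is therefore $|\delta|^{-1}$. The theorem follows, since $\lambda_{\mathbb Q}(0)\in\mathcal O$. ∎

### 4.3. Perrin-Riou's $p$-adic $L$-functions

**Conjecture 4.4.** *There is a system $L$ of $p$-adic $L$-functions with the following property. Whenever $V^D$ is the realization of a motive $\mathcal M$, the form $L(T_{\mathbb Q})$ gives Perrin-Riou's $p$-adic $L$-function of $\mathcal M$, with the Euler factors in $S$ removed.*

This includes the analytic continuation of $L(\mathcal M,s)$ to $s=0$. We use only one consequence of the interpolation formula: if $\mathcal M$ is critical and (4.1) holds, then
$$L_S(\mathcal M,0)\ne0\ \Longrightarrow\ \mathcal L(T)\neq0.\tag{4.2}$$

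**Theorem 4.5.** *Assume Conjecture 4.4. Let $\mathcal M$ be a critical motive with semisimple realization $V^D$, such that $V$ and $V^D$ have no $G_p$-invariants. If $L_S(\mathcal M,0)\ne0$, then $H^1_f(\mathbb Q,V)=0$ and $H^1_f(\mathbb Q,T^*)$ is finite.*

*Proof.* The conclusion does not depend on the coefficients or the lattice. So we may take $T$ to be a direct sum as in §4.2. As $H^0(\mathbb Q_p,V^D)=0$, the dimension of $H^1_f(\mathbb Q_p,V^D)$ equals that of the tangent space of $\mathcal M$. By criticality, this is $\dim(V^D)^+=r$. Thus (4.1) holds, and we conclude by (4.2) and Theorem 4.3. ∎

**Corollary 4.6.** *Assume Conjecture 4.4. Let $A$ be an abelian variety over a number field $k$, with $L(A,1)\ne0$. Then $A(k)$ and the $p$-part of the Tate–Shafarevich group of $A$ are finite.*

*Proof.* By restriction of scalars we may assume that $k=\mathbb Q$. Take $\mathcal M=h^1(A)(1)$ and $V=V_p(A)$, which is semisimple by Faltings' theorem. There are no local invariants, because an abelian variety over $\mathbb Q_p$ has finite torsion. The Euler factors at $s=1$ are finite and non-zero. Now apply Theorem 4.5. ∎
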